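\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Bounded fragmentation for homeomorphisms of simply-connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

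\begin{abstract}
We show that every closed, simply-connected, topological 4-manifold $X$ contains three balls such that each homeomorphism isotopic to the identity is a product of twelve homeomorphisms supported in these balls. It follows that $\Homeo_0(X)$ is strongly distorted and that all of its isometric actions have bounded orbits. Part of the argument is also valid smoothly and for any fundamental group. It shows that $\Diff_0(X)$ is uniformly perfect, and has no unbounded conjugation-invariant norm, for every closed smooth 4-manifold $X$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Calegari and Freedman \cite{CF} proved that homeomorphisms of a sphere are distorted in its homeomorphism group. In an appendix to their article, Cornulier deduced that every isometric action of this group has bounded orbits. Both results rest on one property of $S^n$: an orientation-preserving homeomorphism is a product of a \emph{bounded} number of homeomorphisms supported in \emph{fixed} balls. Mann and Rosendal \cite{MR} showed that, in dimension at least two, this property fails whenever the fundamental group has an element of infinite order. Their work leaves open whether it holds for simply-connected manifolds other than spheres. We settle this in dimension four.

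\begin{theorem}\label{thm:main}
Let $X$ be a closed, simply-connected, topological 4-manifold. There are balls $B_0,B_1,B_2\subset X$ with the following property. Every orientation-preserving homeomorphism of $X$ that induces the identity on $H_2(X)$ is a product of twelve homeomorphisms, each supported in the interior of one of the $B_i$.
\end{theorem}

The homeomorphisms in Theorem~\ref{thm:main} are exactly the elements of $\Homeo_0(X)$, the group of homeomorphisms isotopic to the identity. Combining the theorem with the infinite repetition arguments of \cite{Anderson,CF,LM} gives the following.

\begin{corollary}\label{cor:distortion}
Let $X$ be as in Theorem~\ref{thm:main}, and fix a metric on $X$.
\begin{enumerate}
\item For each $\varepsilon>0$ there is an $N$ such that every element of $\Homeo_0(X)$ is a product of $N$ elements that move each point by less than $\varepsilon$.
\item $\Homeo_0(X)$ is \emph{strongly distorted}. More precisely, for every sequence $(f_n)_{n\geq0}$ in this group there are nine elements in which each $f_n$ is a word of length at most $576(n+1)$. In particular, every element of infinite order is distorted.
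\item Every action of $\Homeo_0(X)$ by isometries on a metric space, continuous or not, has bounded orbits.
\item Every element of $\Homeo_0(X)$ is a product of twelve commutators.
\end{enumerate}
\end{corollary}

The last item has a well-known smooth counterpart. A group is \emph{uniformly perfect} if each element is a product of a bounded number of commutators, and \emph{bounded} if every conjugation-invariant norm on it is bounded. Burago, Ivanov and Polterovich \cite{BIP} raised the problem of deciding for which closed manifolds the group $\Diff_0$ of $C^\infty$ diffeomorphisms isotopic to the identity has these properties. Uniform perfectness is decided for closed orientable manifolds of every dimension except four in \cite{BIP,Tsuboi08,Tsuboi12,BHW}. The proof of Theorem~\ref{thm:main} supplies the remaining dimension.

\begin{theorem}\label{thm:smooth}
Let $X$ be a closed, connected, smooth 4-manifold. Then $\Diff_0(X)$ is bounded, and each of its elements is a product of twenty commutators. In particular, it has no nonzero homogeneous quasimorphism.
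\end{theorem}

Part of our argument resembles the method by which Pyronneau \cite{Pyronneau}, following Boyer \cite{Boyer93}, classifies surfaces with simply-connected complements in a 4-manifold with boundary $S^3$. There, an ambient homeomorphism is handled in two pieces, one on the tubular neighborhood and one on the exterior. Boyer's extension theorem controls the simply-connected piece, and a theorem of Orson and Powell turns the action on homology into an isotopy. We apply these two theorems to a system of discs that carries all of the second homology. In outline, the proof of Theorem~\ref{thm:main} runs as follows.
\begin{enumerate}
\item Remove a ball from $X$ to obtain $W$, and choose disjoint discs $Q\subset W$ with contractible exterior. Boyer's theorem shows that this exterior lies in a ball of $X$ (Proposition~\ref{prop:system}).
\item After three moves the given homeomorphism is supported in $W$. By the theorem of Orson and Powell it is then isotopic to the identity rel.\ boundary.
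\item The isotopy drags a parallel copy of $Q$ across $Q$. We perform all the moves that create intersections before all those that remove them. Each move is supported near an arc, and arcs miss a further copy of $Q$. This writes the homeomorphism as a product of four factors, each preserving a copy of $Q$, however long the isotopy was (Proposition~\ref{prop:four}).
\item We split each factor into pieces supported in the tubular neighborhood and in the exterior (Theorem~\ref{thm:factor}).
\end{enumerate}
The third step has no counterpart in \cite{Pyronneau}. For Theorem~\ref{thm:smooth}, a handle decomposition takes the place of the first two steps.

\subsection*{Previous results on distortion and uniform perfectness}
Militon \cite{Militon} related distortion to fragmentation for surfaces. Mann and Rosendal \cite{MR} showed that fragmentation with respect to a fixed cover by balls gives $\Homeo_0$ of a compact manifold a well-defined quasi-isometry type. Corollary~\ref{cor:distortion}(1) says that this type is trivial for closed simply-connected 4-manifolds. Le Roux and Mann \cite{LM} proved strong distortion for transformation groups of $\R^n$. To our knowledge, spheres were the only closed manifolds for which items (1)--(3) of Corollary~\ref{cor:distortion} were known.

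Burago, Ivanov and Polterovich \cite{BIP} proved that $\Diff_0$ is bounded for spheres and for closed 3-manifolds. Tsuboi proved uniform perfectness in odd dimensions and for even-dimensional manifolds without handles of middle index \cite{Tsuboi08}. He later treated all even dimensions greater than four by means of the Whitney trick \cite{Tsuboi12}. In contrast, Bowden, Hensel and Webb \cite{BHW} constructed unbounded quasimorphisms for closed orientable surfaces of positive genus. We know of no earlier result of this kind for a closed 4-manifold that needs 2-handles, such as $\mathbb{CP}^2$, $S^2\times S^2$ or $T^4$.

The principle that finger moves can be made to precede Whitney moves is classical \cite{Casson,Quinn86,FQ}. We prove a version of it for double cosets that is valid for topological isotopies. Gathering crossings with a skeleton into a single factor also occurs in the odd-dimensional arguments of \cite{BIP,Tsuboi08}.

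\subsection*{Organization}
Section~\ref{sec:exterior} constructs the disc system. Section~\ref{sec:factor} factors an isotopy along an arbitrary disc system. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, Corollary~\ref{cor:distortion} and Theorem~\ref{thm:smooth}.

\subsection*{Conventions}
Unless we say otherwise, manifolds are topological and submanifolds are locally flat. A \emph{ball} in a 4-manifold is the image of the closed unit ball under an embedding of $\R^4$. Isotopies are ambient and start at the identity. For a manifold $M$ without boundary, $G(M)$ is the group of time-one maps of compactly supported isotopies of $M$. If $O\subset M$ is open, then $G(O)\subset G(M)$ by extension by the identity. By the Alexander trick, every compactly supported homeomorphism of $\R^4$ lies in $G(\R^4)$. When we work in the smooth category, all of these maps and isotopies are $C^\infty$. For subsets $A,B$ of a group, $AB$ is the set of products $ab$.

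\section{The topology of disc exteriors}\label{sec:exterior}

In this section we find discs in a punctured simply-connected 4-manifold whose tubular neighborhood and whose exterior each lie in a ball. Write $D_r\subset\R^2$ for the closed disc of radius $r$ about the origin.

\begin{definition}\label{def:system}
Let $W$ be a compact 4-manifold, and let $\Delta$ be a finite, possibly empty, disjoint union of closed 2-discs. A \emph{disc system} is an embedding of $\Delta\times\R^2$ as an open subset of $W$ that meets $\partial W$ in $\partial\Delta\times\R^2$. Its \emph{exterior} is $C:=W\setminus(\Delta\times\Int D_4)$. We set
\[
\Delta_z:=\Delta\times\{z\},\qquad U:=\Int\Delta\times\Int D_5,\qquad V:=\Int W\setminus(\Delta\times D_4).
\]
Thus $V$ is the interior of $C$, and $U\cup V=\Int W$.
\end{definition}

\subsection{Two results on simply-connected 4-manifolds with boundary}
We use the two theorems that drive \cite{Pyronneau}, in the following forms.

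\begin{theorem}[{\cite[Theorem 0.7]{Boyer86}}]\label{thm:boyer}
Let $N_0,N_1$ be compact, oriented, simply-connected 4-manifolds with equal Kirby--Siebenmann invariants, whose boundaries are integral homology spheres. Given an orientation-preserving homeomorphism $\partial N_0\to\partial N_1$ and an isometry $\Lambda\colon H_2(N_0)\to H_2(N_1)$ of intersection forms, there is a homeomorphism $N_0\to N_1$ that extends the former and induces the latter.
\end{theorem}

For a general boundary, Boyer requires the two maps to be compatible on the first and second homology of the boundary, and there is a further obstruction in $H^1(\partial N_1;\Z_2)$. For a homology sphere all of these groups vanish.

\begin{theorem}[{\cite[Corollary C]{OP}}]\label{thm:OP}
Let $W$ be a compact, simply-connected 4-manifold with boundary $S^3$. A homeomorphism of $W$ that is the identity on $\partial W$ and on $H_2(W)$ is isotopic to the identity rel.\ boundary.
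\end{theorem}

This builds on the closed case, due to Perron and Quinn \cite{Perron,Quinn86}; see also \cite{GGHKP}.

\subsection{Moving the exterior into a ball}

\begin{proposition}\label{prop:system}
Let $X$ be a closed, simply-connected 4-manifold. There are a ball $B\subset X$, a disc system in $W:=X\setminus\Int B$, and balls $B_1,B_2\subset X$ such that
\[
\Delta\times D_5\subset\Int B_1\qquad\text{and}\qquad C\subset\Int B_2.
\]
\end{proposition}

\begin{proof}
Orient $X$. We first recall Freedman's model for $X$ \cite[Theorems $1.4'$ and 1.5]{Freedman}. Attach 2-handles to a 4-ball $B$ along a framed link whose linking matrix represents the intersection form of $X$, and call the result $N_0$. Its boundary is an integral homology sphere, so it can be capped off by a compact contractible 4-manifold $C$. The closed manifold $N_0\cup C$ is simply-connected and has the same intersection form as $X$. If this form is even, then $N_0\cup C\cong X$. If it is odd, then tying a trefoil into one component of the characteristic sublink changes the Rokhlin invariant of $\partial N_0$, and hence changes $\ks(N_0\cup C)$. One of the two links therefore gives $X$.

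So we may write $X=N_0\cup C$. Identify the 2-handles with $\Delta\times D_4$, with cores $\Delta\times\{0\}$, and use a collar in $C$ to extend this to a disc system in $W$. Its exterior is $C$. The components of $\Delta\times D_5$ are disjoint balls in the connected manifold $X$. A homeomorphism of $X$ shrinks them and moves them into a single chart, which gives $B_1$.

It remains to find $B_2$. The double $C\cup-C$ is a homotopy 4-sphere, so it is homeomorphic to $S^4$ \cite{Freedman}. Removing the interior of a ball from $\Int(-C)$ leaves a closed 4-ball, by the topological Schoenflies theorem. Identify it with a ball $D\subset X$, preserving orientations. We obtain an orientation-preserving embedding $\iota\colon C\to\Int D$ whose exterior
\[
N_1:=X\setminus\Int\iota(C)\cong X\,\#\,(-C)
\]
is simply-connected. By Mayer--Vietoris, the inclusions of $N_0$ and $N_1$ into $X$ induce isometries on second homology. These determine an isometry $\Lambda\colon H_2(N_0)\to H_2(N_1)$. Additivity of the Kirby--Siebenmann invariant gives $\ks(N_0)=\ks(X)-\ks(C)=\ks(N_1)$.

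By Theorem~\ref{thm:boyer}, the homeomorphism $\iota|_{\partial C}\colon\partial N_0\to\partial N_1$ extends to a homeomorphism $F\colon N_0\to N_1$. Then $\widehat F:=F\cup\iota$ is a homeomorphism of $X$ that carries $C$ into $\Int D$. Take $B_2:=\widehat F^{-1}(D)$.
\end{proof}

\section{Factoring an isotopy along a disc system}\label{sec:factor}

Fix a compact 4-manifold $W$ and a disc system in it. We make no assumption on $\pi_1(W)$. Everything in this section holds in both the topological and the smooth category. Its main result is the following.

\begin{theorem}\label{thm:factor}
Every element of $G(\Int W)$ can be written as
\[
u_0\,v_1\,u_1\,v_2\,u_2\,v_3\,u_3\,v_4\,u_4\qquad\text{with }u_i\in G(U)\text{ and }v_i\in G(V).
\]
\end{theorem}

We use two standard tools.

\begin{itemize}
\item[(E)] \emph{Isotopy extension.} Let $f_t$ be a compactly supported isotopy of $M$, let $K\subset M$ be closed, and let $O$ be an open set containing every $f_t(K)$. Then some isotopy with compact support in $O$ agrees with $f_t$ near $K$. Consequently $f_1\in G(O)\,G(M\setminus K)$. The topological case is due to Edwards and Kirby \cite[Corollary 1.2 and Theorem 5.1]{EK}.
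\item[(T)] \emph{Transversality.} Let $Y$ and $Z$ be submanifolds of a 4-manifold that are closed as subsets, and fix a product neighborhood $Z\times\R^k$. Call $Y$ \emph{vertical along $Z$} if, near $Z$, it coincides with $T\times\R^k$ for some submanifold $T\subset Z$. When $\dim Y<k$, this means that $Y$ misses $Z$. Suppose that $Y$ is vertical outside a compact set $L\subset Z$, and let $O$ be a neighborhood of $L$ in the 4-manifold. Then an element of $G(O)$ makes $Y$ vertical along all of $Z$. The topological case is due to Quinn; see \cite{Quinn88} and \cite[Section 9.5]{FQ}.
\end{itemize}

\begin{notation}
We single out three parallel copies of the discs:
\[
Q:=\Delta_{(0,0)},\qquad Q':=\Delta_{(1,0)},\qquad P:=\Delta_{(3,0)}.
\]
We also set
\[
G:=G(\Int W),\qquad A:=G(\Int W\setminus Q),\qquad A':=G(\Int W\setminus Q').
\]
Elements of $G$ are regarded as maps of $W$ that are the identity near $\partial W$. Let $S(\Delta_z)\subset G$ be the group of time-one maps of those compactly supported isotopies of $\Int W$ that preserve the set $\Delta_z$ at every time. Note that $A\subset S(Q)$ and $A'\subset S(Q')$.
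\end{notation}

Most of the work lies in the next statement.

\begin{proposition}\label{prop:four}
$G=A'\,S(Q)\,A'\,S(P)$.
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
By Proposition~\ref{prop:four}, it suffices to show that $S(\Delta_z)\subset G(U)G(V)G(U)$ for $z\in\Int D_4$. Applying (E) to $K=\Int\Delta\times\{z\}$ and $O=U$ gives
\[
S(\Delta_z)\subset G(U)\,G(\Int W\setminus\Delta_z).
\]
Now let $k$ be the time-one map of an isotopy supported in a compact set $J\subset\Int W\setminus\Delta_z$. Choose a compact set $L\subset\Int\Delta$ and a small open disc $O$ about $z$ such that $J\cap(\Delta\times D_5)\subset L\times(D_5\setminus O)$. Choose a smooth isotopy $r_u$, compactly supported in $\Int D_5$, with $r_1(O)\supset D_4$. Choose also a smooth function $\beta\colon\Delta\to[0,1]$ that equals $1$ on $L$ and vanishes near $\partial\Delta$.

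The map $\rho(p,w):=(p,r_{\beta(p)}(w))$ lies in $G(U)$, and $\rho(J)\subset V$. Hence $\rho k\rho^{-1}\in G(V)$, and so $k\in G(U)G(V)G(U)$.
\end{proof}

The proof of Proposition~\ref{prop:four} has three parts.
\begin{enumerate}
\item We define an equivalence relation on $G$ using finger moves, and show that everything equivalent to the identity lies in $A'S(Q)A'S(P)$.
\item We show that sweeping $Q$ across to $Q'$ preserves the equivalence class.
\item We use the fact that $A$ and $A'$ generate $G$. In this way we never need to put a topological isotopy in general position.
\end{enumerate}

\subsection{Finger moves}
Give $\R^4=\R^3\times\R$ the coordinates $(v,r)=(v_1,v_2,v_3,r)$. Our model consists of two disjoint planes and an arc joining them:
\[
P_0:=\{v_1=0,\ r=0\},\qquad Q_0:=\{v_2=0,\ r=1\},\qquad\gamma_0:=\{0\}\times[0,1].
\]

\begin{definition}
Let $g\in G$. A \emph{finger chart at $g$} is an embedding $\varphi\colon\R^4\to\Int W$ such that $\varphi^{-1}(gP)=P_0$ and $\varphi^{-1}(Q)=Q_0$. Its \emph{arc} is $\varphi(\gamma_0)$. A \emph{finger move at $g$} is any element $\theta\in G(\varphi(\R^4))$, where $\varphi$ is a finger chart at $g$.

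Write $[g]$ for the double coset $S(Q)\,g\,S(P)$, and write $[g]\to[\theta g]$ whenever $\theta$ is a finger move at $g$. We write $g\sim g'$ if $[g]$ and $[g']$ are joined by a finite, possibly empty, chain of arrows pointing in either direction.
\end{definition}

We allow every isotopy supported in the chart, and not only the usual finger move. An arrow out of $[g]$ can be realized at any representative $qgp$, where $q\in S(Q)$ and $p\in S(P)$. Indeed, $q\varphi$ is a finger chart at $qgp$, and $(q\theta q^{-1})(qgp)=q(\theta g)p$.

The next lemma is the step that fails for curves on a surface.

\begin{lemma}\label{lem:thin}
Let $\theta$ be a finger move at $g$. Without changing $g$ or $[\theta g]$, we can replace $\theta$ and its chart so as to achieve either of the following.
\begin{enumerate}
\item The arc misses $K$, where $K$ is either $Q'$ or the arc of a given finger chart at $g$.
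\item The arc is unchanged, and the image of the chart lies in a given neighborhood of it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be the chart and $\gamma$ its arc. Suppose that $e$ is the time-one map of a compactly supported isotopy of $\Int W$ that preserves both $gP$ and $Q$. Then $e\theta e^{-1}$ is a finger move at $g$ with chart $e\varphi$, and
\[
e\theta e^{-1}g=e\,(\theta g)\,(g^{-1}e^{-1}g)\in S(Q)\,\theta g\,S(P).
\]
So we are free to apply such isotopies.

For (1), we first move the endpoints of $\gamma$ off $K$. If $K$ is an arc, it meets $gP\cup Q$ in two points only, and it suffices to slide the endpoints of $\gamma$ slightly along $gP$ and $Q$. If $K=Q'$, the endpoint on $Q$ is already off $K$. The other endpoint lies in a component of $(gP\cap\Int W)\setminus Q$. The closure of this component meets $Q$ or $\partial P$, both of which miss $Q'$, so the component contains a point outside $Q'$. Using a chain of flattening charts for $gP$, slide the endpoint to that point by an isotopy that preserves $gP$ and is supported away from $Q$.

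Now $\gamma\cap K$ is a compact subset of $M:=\Int W\setminus(gP\cup Q)$. Since $1+\dim K<4$, by (T) an element of $G(M)$ moves $\gamma$ off $K$.

For (2), consider the vector field on $\R^3\times\R$ given by $(v,r)\mapsto(-v,b(r))$, where $b$ vanishes on $[0,1]$ and points towards $[0,1]$ elsewhere. It is tangent to $P_0$ and $Q_0$ and vanishes on $\gamma_0$. Cut it off outside a large compact set. Its flow eventually carries the support of the isotopy defining $\varphi^{-1}\theta\varphi$ into
\[
O_\varepsilon:=\{|v|<\varepsilon,\ -\varepsilon<r<1+\varepsilon\},
\]
for any given $\varepsilon>0$. Transport this flow to $W$ by $\varphi$ and apply it. The resulting move lies in $G(\varphi(O_\varepsilon))$. There is a diffeomorphism $\R^4\to O_\varepsilon$ that fixes $\gamma_0$ and under which $P_0$ and $Q_0$ are their own preimages. Composing it with $\varphi$ gives the required chart.
\end{proof}

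\begin{lemma}\label{lem:order}
If $g\sim\id$, then $g\in A'\,S(Q)\,A'\,S(P)$.
\end{lemma}

\begin{proof}
Suppose that $\theta_1$ and $\theta_2$ are finger moves at the same element $k\in G$. By Lemma~\ref{lem:thin}, we may assume that their arcs are disjoint, and then that their charts have disjoint images. Now $\theta_1$ and $\theta_2$ commute, $\theta_2$ is a finger move at $\theta_1k$, and $\theta_1$ is a finger move at $\theta_2k$. Thus a pair of arrows $[\theta_1k]\leftarrow[k]\to[\theta_2k]$ can be replaced by
\[
[\theta_1k]\to[\theta_1\theta_2k]\leftarrow[\theta_2k].
\]
Such a replacement preserves the length of a chain and moves a right-pointing arrow one place to the left. After finitely many replacements, a chain from $[g]$ to $[\id]$ takes the form
\[
[g]\to\cdots\to\omega\leftarrow\cdots\leftarrow[\id].
\]

By Lemma~\ref{lem:thin} again, each arrow can be realized, at any representative of its source, by a move whose chart misses $Q'$. Such a move belongs to $A'$. Since $A'$ is a group, following the arrows one at a time gives $a,b\in A'$ with $[bg]=\omega=[a]$. Hence $g\in b^{-1}S(Q)\,a\,S(P)$.
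\end{proof}

\subsection{Sweeping from $Q$ to $Q'$}
Use coordinates $(t,s)$ on the second factor of $\Delta\times\R^2$, and give this open subset of $W$ its product smooth structure. Let
\[
Z:=\Delta\times[0,1]\times\{0\}
\]
be the region between $Q$ and $Q'$. Fix a smooth vector field on $\R^2$ that is supported in $D_2$ and equals $\partial/\partial t$ near $[0,1]\times\{0\}$, and let $\psi_u$ be its flow. For a smooth function $h\colon\Delta\to\R$, define $c_h\colon W\to W$ by
\[
c_h(p,z):=(p,\psi_{h(p)}(z))
\]
on $\Delta\times\R^2$, and by the identity elsewhere.

These maps fix $P$ pointwise, normalize $G$, and satisfy $c_hc_{h'}=c_{h+h'}$. If $h$ vanishes near $\partial\Delta$, then $c_h\in S(P)$. If $h$ takes values in $[0,1]$, then $Q_h:=c_h(Q)$ is the graph of $h$ in $Z$. We write $c$ for $c_h$ with $h\equiv1$, so that $c(Q)=Q'$ and $cAc^{-1}=A'$.

\begin{lemma}\label{lem:sweep}
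Let $g\in G$. If $gP$ is vertical along $Q$ and along $Q'$, then $g\sim c^{-1}gc$.
\end{lemma}

\begin{proof}
Replacing $g$ by $kg$, with $k\in G(\Int W\setminus(Q\cup Q'))$, changes neither $[g]$ nor $[c^{-1}gc]$. We use this freedom to make $gP$ smooth near $Z$.

Consider the hypersurface $\Int\Delta\times(0,1)\times\{0\}$ in $\Int W\setminus(Q\cup Q')$, with normal coordinate $s$. The surface $gP$ is vertical along it near $Q\cup Q'$ by hypothesis, and misses it near $\partial W$. By (T), we may assume that $gP$ is vertical along the whole hypersurface. Then $T:=gP\cap Z$ is a compact, locally flat 1-manifold, which is smooth and parallel to the $t$-axis near its ends.

A locally flat 1-manifold in a 3-manifold can be smoothed by an isotopy, relative to a region where it is already smooth \cite{Moise}. After a further perturbation, $t|_T$ is a Morse function with distinct critical values, all in $(0,1)$. Extend these isotopies of the hypersurface as products for small $|s|$, and damp them out for larger $|s|$. We have arranged that $gP$ is smooth near $Z$. A graph $Q_h$ is transverse to $gP$ exactly when it is transverse to $T$ in $Z$.

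For $h\colon\Delta\to[0,1]$, set $g_h:=c_h^{-1}gc_h\in G$. Note that $g_hP=c_h^{-1}(gP)$. We must show that the constant functions $0$ and $1$ give equivalent elements.

\begin{claim}\label{claim:transverse}
If $h_u$, $u\in[0,1]$, is a smooth path of such functions and every $Q_{h_u}$ is transverse to $gP$, then $[g_{h_0}]=[g_{h_1}]$.
\end{claim}

Choose a compactly supported, time-dependent smooth vector field on $\Delta\times\R^2$ with the following properties.
\begin{itemize}
\item Near $\partial W$, it is the field that generates $c_{h_u-h_0}$.
\item Along $Q_{h_u}$, it differs from that field by a vector tangent to $Q_{h_u}$.
\item It is tangent to $gP$ in a neighborhood of $Z$ where $gP$ is smooth, and it vanishes near the rest of $gP$.
\end{itemize}
These conditions can be met locally; at the points of $gP\cap Q_{h_u}$ this uses transversality. They are convex, so a partition of unity gives a global field. Its flow $d_u$ preserves $gP$ and carries $Q_{h_0}$ to $Q_{h_u}$.

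The isotopy $q_u:=c_{h_u}^{-1}d_uc_{h_0}$ is the identity near $\partial W$, preserves $Q$, and satisfies $q_u(g_{h_0}P)=g_{h_u}P$. Therefore $p_u:=g_{h_0}^{-1}q_u^{-1}g_{h_u}$ is a compactly supported isotopy of $\Int W$ that preserves $P$. The equation $g_{h_1}=q_1g_{h_0}p_1$ proves Claim~\ref{claim:transverse}.

\begin{claim}\label{claim:critical}
If $t_0$ is a critical value of $t|_T$, then $g_{t_0-\varepsilon}\sim g_{t_0+\varepsilon}$ for all small $\varepsilon>0$.
\end{claim}

We treat a local minimum; for a local maximum, reverse the direction of $t$. By the Morse lemma there are local coordinates $(x,y)$ on $\Int\Delta$ and a number $0<\delta<1$ such that, in the box
\[
\Omega:=\{|x|,\,|y|,\,|s|,\,|t-t_0|<\delta\},
\]
we have $gP=\{y=0,\ t=t_0+x^2\}$. Take $\varepsilon<\delta^2/4$ so small that $[t_0-\varepsilon,t_0+\varepsilon]$ lies in $(0,1)$ and contains no other critical value. Let $\beta\colon\Delta\to[0,1]$ be a smooth function that is supported in the open square $\{|x|,|y|<\delta\}$ and equals $1$ on the smaller square $\{|x|,|y|\leq\delta/2\}$. Put
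\[
h_\pm:=t_0\pm\varepsilon,\qquad m:=h_-+2\varepsilon\beta.
\]

Consider the graphs along the linear path from $m$ to $h_+$. Over the smaller square they all lie at the regular height $t_0+\varepsilon$. Between the two squares they miss $T$, because there $T\cap\Omega$ lies above the height $t_0+\delta^2/4$. Outside the larger square they are horizontal and meet no critical point. So all of them are transverse to $T$, and Claim~\ref{claim:transverse} gives $[g_m]=[g_{h_+}]$.

It remains to show that $[g_{h_-}]\to[g_m]$. Identify each $t$-interval of $\Omega$ with the $r$-axis, smoothly in $x$, so that $t_0+x^2$ corresponds to $0$ and $t_0-\varepsilon$ corresponds to $1$. Stretch the coordinates $(y,s,x)$ to coordinates $(v_1,v_2,v_3)$ on $\R^3$. This identifies
\[
(\Omega,\ gP\cap\Omega,\ Q_{h_-}\cap\Omega)\cong(\R^4,P_0,Q_0).
\]
Hence $c_{h_-}^{-1}(\Omega)$ is the image of a finger chart at $g_{h_-}$.

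Cutting off the vector field $2\varepsilon\beta\,\partial/\partial t$ gives an isotopy $\theta_u$, compactly supported in $\Omega$, that carries $Q_{h_-}$ to $Q_{h_-+2u\varepsilon\beta}$. The isotopy $c_{h_-+2u\varepsilon\beta}^{-1}\,\theta_u\,c_{h_-}$ preserves $Q$ and is the identity near $\partial W$. So $q:=c_m^{-1}\theta_1c_{h_-}$ lies in $S(Q)$. Finally,
\[
g_m=q\cdot\bigl(c_{h_-}^{-1}\theta_1^{-1}c_{h_-}\bigr)\cdot g_{h_-}\cdot c_{2\varepsilon\beta}.
\]
The second factor is a finger move at $g_{h_-}$, and the last factor lies in $S(P)$. This proves Claim~\ref{claim:critical}.

The lemma follows by applying Claim~\ref{claim:critical} at each critical value, and Claim~\ref{claim:transverse} to the constant functions in between.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:four}}
We first check that $A$ and $A'$ generate $G$. Let $f_t$ be a compactly supported isotopy of $\Int W$. Since $Q$ and $Q'$ are compact and disjoint, there is a subdivision $0=t_0<\dots<t_n=1$ such that $f_tf_{t_i}^{-1}(Q)$ misses $Q'$ for $t\in[t_i,t_{i+1}]$. By (E), each $f_{t_{i+1}}f_{t_i}^{-1}$ lies in $A'A$.

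Now define
\[
\E:=\{g\in G: gP\text{ is vertical along }Q\text{ and }g\sim\id\},\qquad\E':=c\,\E\,c^{-1}.
\]
Thus $g\in\E'$ if and only if $gP$ is vertical along $Q'$ and $c^{-1}gc\sim\id$. We record three facts.
\begin{enumerate}
\item[(a)] $\id\in\E$, because $P$ misses $Q$.
\item[(b)] $A\E=\E$, because elements of $A$ lie in $S(Q)$ and are the identity near $Q$. Conjugating by $c$ gives $A'\E'=\E'$.
\item[(c)] If $gP$ is vertical along both $Q$ and $Q'$, then $g\in\E$ if and only if $g\in\E'$. This is Lemma~\ref{lem:sweep}.
\end{enumerate}

We claim that $A'\E=A\E'$. Let $k\in A'$ and $g\in\E$. Choose an open neighborhood $O$ of $Q'$ that misses $Q$ and the support of $k$. By (T), there is an element $e\in G(O\cap\Int W)\subset A$ such that $egP$ is vertical along $Q'$. Then $eg\in\E$ by (b), so $eg\in\E'$ by (c), and so $keg\in\E'$ by (b). Since $e$ and $k$ have disjoint supports, they commute, and
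\[
kg=e^{-1}(keg)\in A\E'.
\]
Hence $A'\E\subset A\E'$. The same argument, with the roles of $(Q,A,\E)$ and $(Q',A',\E')$ exchanged, gives the reverse inclusion.

The set $A'\E=A\E'$ is invariant under left multiplication by $A'$ and by $A$, and it is nonempty by (a). It is therefore all of $G$. By Lemma~\ref{lem:order},
\[
G=A'\E\subset A'\,S(Q)\,A'\,S(P).
\]
This proves Proposition~\ref{prop:four}. \qed

\section{Proofs of the main results}\label{sec:proof}

\subsection{The proof of Theorem~\ref{thm:main}}
Take $B$, $W$, the disc system, $B_1$ and $B_2$ from Proposition~\ref{prop:system}. In a chart for $B$, choose larger concentric balls $B^+$ and $B_0$ with $B\subset\Int B^+$ and $B^+\subset\Int B_0$, and let $x_0$ be their center. If $\Delta$ is empty, take $B_1=B_0$. The interiors of $B_0,B_1,B_2$ cover $X$. Each of them meets $\partial B$, and hence meets $\Int B_0$. Write $G_i:=G(\Int B_i)$, so that $G(U)\subset G_1$ and $G(V)\subset G_2$.

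Let $f$ be an orientation-preserving homeomorphism of $X$ that induces the identity on $H_2(X)$. Choose $i$ with $f(x_0)\in\Int B_i$, and choose $a\in G_i$ with $af(x_0)\in\Int B_0$. On a small ball about $x_0$, the map $af$ is an orientation-preserving embedding into $\Int B_0\cong\R^4$. By the stable homeomorphism and annulus theorems \cite{Quinn82}, there is a $b\in G_0$ such that $baf$ is the identity near $x_0$. For a suitable radial expansion $\rho\in G_0$, the homeomorphism
\[
f':=\rho\,b\,a\,f\,\rho^{-1}
\]
is then the identity on $B^+$.

The maps $a$, $b$ and $\rho$ are isotopic to the identity, so $f'$ induces the identity on $H_2(X\setminus\Int B^+)\cong H_2(X)$. Theorem~\ref{thm:OP}, applied to $X\setminus\Int B^+$, shows that $f'\in G(\Int W)$. By Theorem~\ref{thm:factor}, $f'$ is a product of nine elements of $G_1\cup G_2$. Therefore
\[
f=a^{-1}\cdot(b^{-1}\rho^{-1})\cdot f'\cdot\rho
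\]
is a product of $1+1+9+1=12$ elements of $G_0\cup G_1\cup G_2$. \qed

\begin{remark}
Two balls do not suffice unless $X\cong S^4$. Indeed, the interiors of the balls must cover $X$, and a cover by two contractible open sets forces the intersection form to vanish. We do not know whether a bounded number of factors in fixed balls suffices when $\pi_1(X)$ is finite and nontrivial.
\end{remark}

\subsection{Distortion}
The next lemma is standard; the construction goes back to Anderson \cite{Anderson}, and is used in this way in \cite{CF,Militon,LM}. We include it to obtain the stated constants.

\begin{lemma}\label{lem:swindle}
Let $D\subset X$ be a ball and let $(h_n)_{n\geq0}$ be a sequence in $G(\Int D)$. There are $\alpha,\sigma,\tau\in\Homeo_0(X)$ such that
\[
h_n=[\sigma^{-n}\alpha\sigma^n,\tau]\qquad\text{for all }n\geq 0.
\]
In particular, $h_n$ is a word of length at most $4n+4$ in these three elements.
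\end{lemma}

\begin{proof}
Work in a chart $\R^4$ for $D$, and let $D'$ be a larger concentric ball. Choose $\tau\in G(\Int D')$ such that the sets $\tau^k(D)$, $k\geq0$, are disjoint and converge to a point. Choose $\sigma\in G(\R^4)$ with the same property for $D'$. The infinite products
\[
\alpha_n:=\prod_{k\geq0}\tau^kh_n\tau^{-k},\qquad\alpha:=\prod_{n\geq0}\sigma^n\alpha_n\sigma^{-n}
\]
are compactly supported homeomorphisms of the chart, and $[\alpha_n,\tau]=\alpha_n\tau\alpha_n^{-1}\tau^{-1}=h_n$. The map $\sigma^{-n}\alpha\sigma^n$ preserves $D'$ and agrees with $\alpha_n$ there. Since $\tau$ is supported in $D'$, the formula follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:distortion}]
For (1), fix $r_i\in\Homeo_0(X)$ such that $r_i(B_i)$ has diameter less than $\varepsilon$. Subdividing isotopies, we find an $\ell$ such that each $r_i^{\pm1}$ is a product of $\ell$ elements that move points by less than $\varepsilon$. If $h\in G_i$, then $r_ihr_i^{-1}$ also moves points by less than $\varepsilon$. By Theorem~\ref{thm:main}, we can take $N=12(2\ell+1)$.

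For (2), use Theorem~\ref{thm:main} to write $f_n=h_{12n}h_{12n+1}\cdots h_{12n+11}$, with each $h_j$ in one of the $G_i$. For $i=0,1,2$, apply Lemma~\ref{lem:swindle} to the sequence whose $j$th term is $h_j$ if $h_j\in G_i$, and is the identity otherwise. This gives nine elements in which each $h_j$ is a word of length at most $4j+4$. Hence $f_n$ is a word of length at most $12(48n+48)=576(n+1)$. Taking $f_n=f^{2^n}$ shows that each $f$ of infinite order is distorted.

For (3), we repeat Cornulier's argument from the appendix to \cite{CF}. Suppose that the orbit of a point $y$ is unbounded, and choose $f_n$ with $d(y,f_ny)\geq(n+1)^2$. By (2) and the triangle inequality, $d(y,f_ny)$ grows at most linearly in $n$. This is a contradiction.

Item (4) holds because each of the twelve factors is a commutator, by Lemma~\ref{lem:swindle}.
\end{proof}

\begin{remark}
Corollary~\ref{cor:distortion}(1) makes Boyer's uniqueness theorem \cite{Boyer93} uniform. Any two homologous closed oriented surfaces in $X$ of the same genus, with simply-connected complements, are related by $N$ ambient homeomorphisms that each move points by less than $\varepsilon$. The number $N$ does not depend on the surfaces, their genus or their homology class.
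\end{remark}

\subsection{The proof of Theorem~\ref{thm:smooth}}
We now work in the smooth category, so that $G(X)=\Diff_0(X)$. A connected open manifold $M$ is \emph{portable} \cite{BIP} if it has a compact subset $M_0$ with two properties: the flow of some complete vector field eventually carries every compact set into $M_0$, and some element of $G(M)$ displaces $M_0$ from itself. We use the following result.

\begin{theorem}[{\cite{BIP}; see also \cite{Tsuboi08}}]\label{thm:portable}
If $M$ is portable, then $G(M)$ is bounded, and each of its elements is a product of two commutators.
\end{theorem}

The interior of a connected 4-dimensional handlebody with only 0- and 1-handles is portable. One takes $M_0$ to be a thin neighborhood of a spine, which can be displaced by general position.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Choose a handle decomposition of $X$ with one 0-handle and one 4-handle. Let $\Gamma_1$ be a graph that is a spine for the union of the 0- and 1-handles. Let $\Gamma_2$ be such a graph for the union of the 3- and 4-handles. For $i=1,2$, the manifold $X\setminus\Gamma_i$ is diffeomorphic to the interior of a compact handlebody $W_i$ with one 0-handle and with all other handles of index $1$ or $2$.

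The cocores of the 2-handles form a disc system in $W_i$. Let $U_i$ and $V_i$ be the associated open sets of Definition~\ref{def:system}, regarded as subsets of $X$. Then $V_i$ is the interior of a connected handlebody with only 0- and 1-handles, and $U_i$ is a finite disjoint union of copies of $\R^4$. The conclusion of Theorem~\ref{thm:portable} passes to finite direct products, so it holds for all four groups
\begin{equation}\label{eq:groups}
G(U_1),\quad G(V_1),\quad G(U_2),\quad G(V_2).
\end{equation}
Apply Theorem~\ref{thm:factor} to $W_i$, and move the factors $u_j$ to the right. This shows that each element of $G(X\setminus\Gamma_i)$ is a product of four conjugates of elements of $G(V_i)$ and one element of $G(U_i)$.

Let $f_t$ be a smooth isotopy of $X$. The track $\bigcup_tf_t(\Gamma_1)$ is a piecewise smooth image of a finite 2-complex. Since $2+1<4$, general position gives an $e\in G(X)$ such that $e(\Gamma_2)$ misses this track. By (E),
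\[
f_1\in G(X\setminus e(\Gamma_2))\,G(X\setminus\Gamma_1)=e\,G(X\setminus\Gamma_2)\,e^{-1}\,G(X\setminus\Gamma_1).
\]
Hence every element of $G(X)$ is a product of ten conjugates of elements of the groups \eqref{eq:groups}. It is therefore a product of twenty commutators.

A conjugation-invariant norm on $G(X)$ restricts to a bounded norm on each of the groups \eqref{eq:groups}, so it is bounded by ten times the largest of the four bounds. Finally, a homogeneous quasimorphism is bounded on commutators. It is therefore bounded on $G(X)$, and so it vanishes.
\end{proof}

\end{document}
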